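\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\len}{\mathit{len}}
\newcommand{\rise}{\mathit{rise}}
\newcommand{\capa}{\mathit{cap}}

\begin{document}

\title{An $\tilde{O}(\sqrt{n})$-Approximation Algorithm for\\ Directed Edge-Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $\tilde{O}(\sqrt n)$-approximation
algorithm for the maximum edge-disjoint paths problem in arbitrary
directed graphs with $n$ vertices. The best earlier ratio in terms of $n$
was $\tilde{O}(n^{2/3})$, due to Varadarajan and Venkataraman. The new
exponent matches both the $n^{1/2-\epsilon}$ hardness of approximation and
the $\Omega(\sqrt n)$ integrality gap of the flow relaxation.
\end{abstract}

\section{Introduction}
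An instance of the \emph{edge-disjoint paths} problem (EDP) consists of a
directed graph $G=(V,E)$ with $n$ vertices and $m$ edges, and a list of
requests $(s_i,t_i)$ with profits $p_i>0$. A \emph{routing} selects some
requests and joins $s_i$ to $t_i$ by a path for each selected $i$, so that
no two paths share an edge. The goal is a routing of maximum total profit.
As a function of $m$, the best possible approximation ratio is about
$\sqrt m$. Chekuri and Khanna \cite{CK} pointed out in 2003 that this does
not determine the ratio as a function of $n$, and the exponent has been
known only to lie between $1/2$ and $2/3$ since 2004.

We show that the exponent is $1/2$. Our algorithm rounds the
multicommodity flow relaxation and loses a factor of
$\tilde{O}(\sqrt n)$.\footnote{The notation $\tilde{O}$ hides factors
polynomial in $\log n$. The exact bound is
$O(\sqrt n\,(\log n\log\log n)^{3/2})$; see Theorem~\ref{result}.} It
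allows arbitrary profits and parallel edges. It also extends to
unsplittable flow, provided that no demand exceeds the smallest capacity.

\subsection{Related Work}
Kleinberg \cite{Kleinberg} obtained the ratio $O(\sqrt m)$ for unit
profits. Baveja and Srinivasan \cite{BS} and Azar and Regev \cite{AR}
reached the same ratio for unsplittable flow. Guruswami et al.\
\cite{GKRSY} proved that directed EDP is NP-hard to approximate within
$m^{1/2-\epsilon}$ for every fixed $\epsilon>0$. Their instances are
sparse, so in terms of $n$ the hardness is $n^{1/2-\epsilon}$. The grid
example of Garg et al.\ \cite{GVY} shows that the flow relaxation has
integrality gap $\Omega(\sqrt n)$, and this holds even in directed acyclic
graphs (DAGs); see \cite{CKS}.

Chekuri and Khanna \cite{CK} proved that the greedy algorithm has ratio
$O(n^{4/5})$ in simple directed graphs, and they gave an
$\tilde{O}(\sqrt n)$-approximation for DAGs. Chekuri et al.\ \cite{CKS}
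proved an $O(\sqrt n)$ bound on the integrality gap for undirected graphs
and for DAGs; see also Nguyen \cite{Nguyen}. Chalermsook et al.\
\cite{CLN} extended the $n^{1/2-\epsilon}$ hardness to DAGs. For simple
directed graphs that may contain cycles, Varadarajan and Venkataraman
\cite{VV} improved the analysis of the greedy algorithm to
$\tilde{O}(n^{2/3})$. We know of no smaller exponent for dense directed
graphs, even with unit profits.

\section{Algorithm}\label{algorithm}
We assume that $G$ has no loops and that $s_i\neq t_i$ for all $i$. Paths
are simple, and paths of different requests are regarded as different
objects. A \emph{flow} $f$ gives a value $f_P\geq0$ to each path $P$ of
each request, such that
\[
 x_i:=\sum_{P\text{ of request }i}f_P\leq1\quad\text{for all }i,
 \qquad
 \sum_{P\ni e}f_P\leq1\quad\text{for all }e\in E.
\]
Its profit is $\Pi=\sum_i p_ix_i$. The paths with $f_P>0$ are the
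\emph{flow paths}. Linear programming yields a flow of maximum profit with
polynomially many flow paths, and no routing has a larger profit. Requests
with $x_i=0$ are discarded.

Let $E[Y]$ be the set of edges with both ends in $Y$, let
$\alpha^+=\max\{\alpha,0\}$, and let $\log$ have base 2. For a function on
vertices or edges, its value on a set means its sum over that set. Put
\[
 \ell=\lceil\log(7n)\rceil,\qquad q=\lceil\log\ell\rceil,\qquad L=12q\ell .
\]
Since $n\geq2$, we have $q\geq2$ and $L\geq24\ell$.

The algorithm receives a flow $f$ and a target profit $\lambda$. Write
$K=\Pi/\lambda$. Until Section~\ref{discussion}, where we choose $\lambda$
and treat general inputs, we assume that $\lambda$ and all $p_i$ are
integer powers of two, and that
\begin{equation}\label{assume}
 \lambda/n^2\leq p_i\leq\lambda\quad\text{for all }i,
 \qquad K\geq6L^{3/2}\sqrt n .
\end{equation}
Thus $h_i:=\lambda/p_i$ is a power of two between $1$ and $n^2$. Let
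$H=\max_i h_i$.

The main procedure, \textsc{Route}, is shown in Figure~\ref{algo}. It
first gives every edge an independent uniform label from $[0..H-1]$. For a
power of two $h$ with $1\leq h\leq H$ and for $c\in[0..h-1]$, let the
\emph{class} $E_{h,c}$ consist of the edges whose label is congruent to
$c$ modulo $h$. An \emph{offer} is a triple $o=(i,c,R)$, where
$c\in[0..h_i-1]$ and $R$ is any path from $s_i$ to $t_i$. The edges of $R$
outside $E_{h_i,c}$ are the \emph{foreign} edges of the offer, and
$\nu(o)$ is their number. \textsc{Route} solves the following linear
program, which has a variable $y_o\geq0$ for each offer:
\begin{equation}\label{lp}
\begin{array}{lll}
 \text{minimize}&\displaystyle\sum_{o=(i,c,R)}p_i\,\nu(o)\,y_o\\[3ex]
 \text{subject to}&\displaystyle\sum_R y_{(i,c,R)}=x_i/h_i
   &\text{for all $i$ and $c\in[0..h_i-1]$},\\[3ex]
 &\displaystyle\sum_{(i,c,R):\,e\in R}y_{(i,c,R)}\leq29L
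   &\text{for all }e\in E.
\end{array}
\end{equation}
The program is feasible, since we can divide each $f_P$ evenly among the
values of $c$. Let $C$ be its optimum. If $C$ is small, then
\textsc{Sample} rounds an optimal solution directly.

Otherwise we use the dual. Let $w_e\geq0$ be optimal dual variables for
the edge constraints, and define edge lengths
\[
 \len_{i,c}(e)=\begin{cases} w_e&\text{if }e\in E_{h_i,c},\\
 w_e+p_i&\text{otherwise.}\end{cases}
\]
Let $d_{i,c}(u,v)$ be the distance from $u$ to $v$ in $G$ under these
lengths, and let
\[
 d_i(u,v)=\frac1{h_i}\sum_{c=0}^{h_i-1}d_{i,c}(u,v).
\]
Then $d_i$ satisfies the directed triangle inequality, it is finite
exactly when $u$ can reach $v$, and $d_i(u,v)\leq w_e+p_i$ for every edge
$e=(u,v)$.

The procedure \textsc{Order} maintains an ordered partition of $V$ into
\emph{blocks}. It also maintains, for each flow path, a partition of its
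vertices into subpaths called \emph{pieces}. A piece may be a single
vertex. If $Q$ is a piece from $a$ to $b$ of a flow path $P$ of request
$i$, we write $f(Q)=f_P$, $p(Q)=p_i$, and $d(Q)=d_i(a,b)$. We call $d(Q)$
the \emph{span} of $Q$. Each piece is \emph{active}, \emph{short}, or
\emph{broken}. An active piece lies inside one block, and a piece that is
no longer active is never changed. In each iteration, \textsc{Split}
divides the block that holds an active piece of largest span. At the end,
\textsc{Hub} builds a routing through a vertex that lies on many short
pieces.

\begin{figure}[!ht]
\noindent\hrulefill
\begin{tabbing}
\hspace*{1.6em}\=\hspace*{1.3em}\=\hspace*{1.3em}\=\hspace*{1.3em}\=\kill
\textsc{Route}$(f,\lambda)$\\
1\> label the edges at random\\
2\> solve (\ref{lp}), obtaining $y$, $w$, and $C$\\
3\> \textbf{if} $C\leq2L^2\lambda n$ \textbf{then return} \textsc{Sample}$(y)$\\
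4\> \textbf{else return} \textsc{Hub}(\textsc{Order}$(w)$)\\[1em]
\textsc{Order}$(w)$\\
1\> let $V$ be the only block, and let each flow path be one active piece\\
2\> \textbf{loop}\\
3\>\> mark as short every active piece $Q$ with $d(Q)<L\,p(Q)$\\
4\>\> \textbf{if} no piece is active \textbf{then return} the short pieces\\
5\>\> $Q^*:=$ an active piece of largest span; $U:=$ its block\\
6\>\> $(U_1,U_2):=\textsc{Split}(U,Q^*)$; replace $U$ by $U_1$ followed by $U_2$\\
7\>\> \textbf{for} each active piece $Q$ inside $U$\\
8\>\>\> \textbf{if} $Q$ has an edge from $U_2$ to $U_1$ \textbf{then} mark $Q$ as broken\\
9\>\>\> \textbf{else if} $Q$ meets both $U_1$ and $U_2$ \textbf{then}\\
10\>\>\>\> replace $Q$ by the active pieces $Q\cap U_1$ and $Q\cap U_2$
\end{tabbing}
\vspace{-1em}\noindent\hrulefill
\caption{The rounding algorithm.}\label{algo}
\end{figure}

\vspace{1em}
\noindent\textbf{The idea behind the algorithm.} Suppose that all profits
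are 1. If the flow paths have $\tilde{O}(\sqrt n)$ edges on average, then
sampling routes about $\lambda$ of them. If they are longer, then some
vertex carries $\lambda$ units of flow. In a DAG the edges used before
this vertex differ from those used after it, so integrality of
single-commodity flows gives a routing. This is the method of Chekuri et
al.\ \cite{CKS}. In a general graph there is no topological order to keep
the two sets of edges apart. We therefore construct an order, and pay for
the pieces that run against it.

The accounting resembles the analysis of online topological ordering by
Liu and Chao \cite[Theorems 5 and 6]{LC}, which refines that of Ajwani et
al.\ \cite{AFM}. Using LP duality and a potential on the vertices, they
bound the sum of all displacements truncated at a threshold. They then
divide this sum by the displacement that an expensive step must cause. We
use a different inequality. Once a request may cross a
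random class of edges without penalty, the truncated rises of its distance
potential add up to only $\tilde{O}(\lambda)$ per vertex, apart from a
term in $w$, however dense $G$ is (Theorem~\ref{key}). A piece of span $D$
therefore yields a cut whose size is about this total divided by $D$. Each
unit of flow broken by the cut costs at most $D$, so the scale $D$
cancels.

Several standard tools also appear. Splitting the edges into random
classes is familiar from Karger's work on undirected flows \cite{Karger},
and Lemma~\ref{good} is a union bound of the Occam type \cite{BEHW}. The
choice of radius in \textsc{Split} is Seymour's region growing
\cite{Seymour,ENSS}. All sampling steps are randomized rounding \cite{RT}
with alteration \cite{Srinivasan}.

\section{Subroutines}\label{subroutines}

\subsection{Sampling Offers}
\textsc{Sample}$(y)$ draws each offer $o$ independently with probability
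$y_o/(8K)$. It keeps a drawn offer $o=(i,c,R)$ if every other drawn offer
$(i',c',R')$ satisfies the following conditions.
\begin{enumerate}\itemsep=-2pt
\item[(S1)] $i'\neq i$.
\item[(S2)] If $h_{i'}\leq h_i$, then $c'\not\equiv c\pmod{h_{i'}}$.
\item[(S3)] $R'$ contains no foreign edge of $o$.
\end{enumerate}
It returns the paths of the kept offers.

\subsection{Splitting a Block}\label{splitting}
Let $E_v$ be the set of edges incident with $v$, and define the
\emph{volume}
\[
 \mu(v)=6\lambda\ell+w(E)/n+3w(E_v).
\]
We have
\begin{equation}\label{volume}
 \mu(V)=6\lambda\ell n+7w(E),\qquad
 \mu(v)\geq\mu(V)/(7n)\quad\text{for all }v.
\end{equation}

Consider a call \textsc{Split}$(U,Q^*)$. Let $Q^*$ run from $a$ to $b$ and
belong to request $i$, and put $D=d(Q^*)$. By line 3 of \textsc{Order},
$D\geq Lp_i$. By the triangle inequality, the sets
$\{v\in U:d_i(a,v)\leq D/3\}$ and $\{v\in U:d_i(v,b)\leq D/3\}$ are
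disjoint. If the first has volume at most $\mu(U)/2$, we are in the
\emph{forward case} and set $\psi(v)=d_i(a,v)$. Otherwise the second has
volume at most $\mu(U)/2$; this is the \emph{backward case}, and we set
$\psi(v)=d_i(v,b)$. For $0\leq r\leq D/3$ define
\[
 B(r)=\{v\in U:\psi(v)\leq r\},\qquad
 g(r)=\log\frac{\mu(U)}{\mu(B(r))}.
\]
The set $B(r)$ contains $a$ or $b$. Hence $g$ is nonincreasing with values
in $[1,\ell]$, by (\ref{volume}). The \emph{boundary edges} of $B(r)$ are
the edges of $E[U]$ that leave $B(r)$ in the forward case, and those that
enter it in the backward case. The radius is chosen in three steps.
\begin{enumerate}
\item[a.] Divide $[0,D/3]$ into $q$ equal intervals, and take one of them,
$[r',r'']$, with $g(r')\leq2g(r'')$. If there were none, we would have
$g(0)>2^q\geq\ell$.
\item[b.] Let $N=\lceil g(r'')\rceil$. Divide $[r',r'']$ into $N$ equal
intervals, and take one of them, $[r_1,r_2]$, with
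$\mu(B(r_2))\leq2\mu(B(r_1))$. There is one because $g(r')-g(r'')\leq N$.
Since $N\leq\ell$, its width $\delta=D/(3qN)$ is at least $4p_i$.
\item[c.] Take $r\in[r_1,r_1+\delta/2]$ such that $X=B(r)$ has the fewest
boundary edges.
\end{enumerate}
\textsc{Split} returns $(U_1,U_2)=(U\setminus X,X)$ in the forward case
and $(U_1,U_2)=(X,U\setminus X)$ in the backward case. Both parts are
nonempty, and the edges from $U_2$ to $U_1$ are exactly the boundary edges
of $X$.

\subsection{Routing Through a Hub}\label{hubbing}
For $j=1,\ldots,\ell$, say that a short piece has \emph{type} $j$ if its
number of vertices lies in $[2^{j-1},2^j-1]$. Let $S_j$ be the sum of
$f(Q)p(Q)$ over the short pieces of type $j$, and let $S=\sum_jS_j$.

\textsc{Hub} takes a type $j$ that maximizes $jS_j$ and sets
$\kappa=\lceil\ell/j\rceil$. It then takes a vertex $z$ that maximizes the
sum of $f(Q)p(Q)$ over the short pieces of type $j$ containing $z$. The
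flow paths of these pieces are the \emph{candidates}. A candidate $P$ has
exactly one piece containing $z$. The edges of $P$ with at least one end
in that piece are its \emph{critical} edges, and there are at most $2^j$
of them.

Each candidate $P$ is drawn independently with probability $f_P/2^{j+3}$.
A drawn path $P$ is kept if the following conditions hold.
\begin{enumerate}\itemsep=-2pt
\item[(H1)] No other drawn path belongs to the same request.
\item[(H2)] No other drawn path contains a critical edge of $P$.
\item[(H3)] Each edge of $P$ lies on fewer than $\kappa$ other drawn paths.
\end{enumerate}

Let $E^-$ and $E^+$ be the sets of edges that kept paths use before $z$
and after $z$, respectively. We form a network with two copies $v^-,v^+$
of each vertex $v$, except that $z^-=z^+=z$. Each edge $(u,v)\in E^-$
gives an edge $(u^-,v^-)$, and each edge $(u,v)\in E^+$ gives an edge
$(u^+,v^+)$. These edges have profit 0. Each request $i$ with a kept path
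gives a \emph{return edge} $(t_i^+,s_i^-)$ of profit $p_i$. All capacities
are 1. \textsc{Hub} computes an integral circulation of maximum profit,
and routes the requests whose return edges it uses, as described in
Lemma~\ref{hubcorrect}.

\section{Correctness}
This section shows that the output is a routing for every outcome of the
random choices. We begin with \textsc{Sample}.

\begin{lemma}\label{samplecorrect}
The paths returned by \textsc{Sample} form a routing.
\end{lemma}
\begin{proof}
By (S1), they belong to different requests. Suppose that kept offers
$(i,c,R)$ and $(i',c',R')$ share an edge $e$, where $h_{i'}\leq h_i$. By
(S3), $e$ is foreign to neither offer. Its label is therefore congruent to
$c$ modulo $h_i$ and to $c'$ modulo $h_{i'}$. Since $h_{i'}$ divides
$h_i$, we get $c\equiv c'\pmod{h_{i'}}$, contrary to (S2).
\end{proof}

\textsc{Order} stops after at most $n-1$ splits. Let
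$T:V\rightarrow[1..n]$ be a linear order that lists the final blocks in
their order.

\begin{lemma}\label{order}
Let $Q$ be a short piece of a flow path $P$, let $z\in Q$, and let $u$ be
a vertex of $P$ outside $Q$. If $u$ comes before $Q$ on $P$, then
$T(u)<T(z)$. If $u$ comes after $Q$, then $T(u)>T(z)$.
\end{lemma}
\begin{proof}
The following invariants hold at the start of each iteration, for every
active piece $Q$ of every flow path $P$.
\begin{enumerate}\itemsep=-2pt
\item $Q$ lies inside a single block.
\item The vertices of $P$ before $Q$ lie in earlier blocks.
\item The vertices of $P$ after $Q$ lie in later blocks.
\end{enumerate}
They are true initially. Splitting $U$ preserves them for pieces outside
$U$, and for pieces inside $U_1$ or inside $U_2$. A piece that meets both
parts and is not broken has no edge from $U_2$ to $U_1$. It consists of a
subpath in $U_1$ followed by a subpath in $U_2$, and both subpaths satisfy
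the invariants.

Thus the invariants hold for $Q$ when it is marked as short. Later
iterations only refine the ordered partition, so the required inequalities
hold in $T$.
\end{proof}

\begin{lemma}\label{hubcorrect}
Given an integral circulation in the network of \textsc{Hub}, we can find
in polynomial time a routing of the set $J$ of requests whose return edges
it uses.
\end{lemma}
\begin{proof}
We first show that $E^-\cap E^+=\emptyset$. Suppose that a kept path $P$
uses $e$ before $z$ and a kept path $P'$ uses $e$ after $z$. Paths are
simple, so $P\neq P'$. By (H2), $e$ is critical for neither path.
Lemma~\ref{order} applied to $P$ places both ends of $e$ before $z$ in
$T$. Applied to $P'$, it places them after $z$. This is a contradiction.

Now restrict the circulation to the edges that come from $E^-$. At each
vertex $v^-\neq z$, the outflow exceeds the inflow by the number of
$i\in J$ with $s_i=v$. Flow decomposition gives edge-disjoint paths in
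$E^-$, one from $s_i$ to $z$ for each $i\in J$; the path is empty if
$s_i=z$. Likewise we obtain edge-disjoint paths in $E^+$, one from $z$ to
$t_i$ for each $i\in J$. Joining the two paths of each request gives
pairwise edge-disjoint walks in $G$, and each walk contains a path from
$s_i$ to $t_i$.
\end{proof}

\begin{theorem}\label{correctness}
\textsc{Route} runs in polynomial time and returns a routing.
\end{theorem}
\begin{proof}
The output is a routing by Lemmas~\ref{samplecorrect} and
\ref{hubcorrect}. Program (\ref{lp}) is a minimum-cost multicommodity flow
problem with nonnegative costs and at most $n^2$ commodities per request.
Solving its edge formulation gives $w$, and path decomposition gives an
optimal $y$ of polynomial support. \textsc{Split} needs only shortest-path
computations and comparisons of rational numbers, and step c involves at
most $n$ different sets. Finally, a network with integer capacities has a
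maximum-profit circulation that is integral, and one can be found in
polynomial time.
\end{proof}

\section{Approximation Ratio}
We now bound the expected profit. We first prove that a large value of $C$
forces a large value of $S$, and then analyze the two branches of
\textsc{Route}.

\subsection{Properties}
Given $Y\subseteq V$ and a function $\rho:Y\rightarrow\mathbb Z$, let
$A(Y,\rho)$ be the set of edges $(u,v)\in E[Y]$ with $\rho(u)<\rho(v)$.
Call the labeling \emph{good} if, for every class $E_{h,c}$, every $Y$,
and every $\rho$,
\begin{equation}\label{goodineq}
 |A(Y,\rho)|\leq2h\,|A(Y,\rho)\cap E_{h,c}|+6h\ell\,|Y| .
\end{equation}
We need this for all $Y$ and $\rho$ at once, because $w$ depends on the
labels.

\begin{lemma}\label{good}
The labeling is good with probability at least $0.99$.
\end{lemma}
\begin{proof}
Fix $h$, $c$, $Y$, and $\rho$, with $\sigma=|Y|\geq1$. Let
$\beta=|A(Y,\rho)|$ and $Z=|A(Y,\rho)\cap E_{h,c}|$. The variable $Z$ is
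binomial with parameters $\beta$ and $1/h$, so
\[
 \mathbb E[\exp(-Z)]=\Bigl(1-\frac{1-\exp(-1)}{h}\Bigr)^{\beta}
 \leq\exp\Bigl(-\frac{\beta}{2h}\Bigr).
\]
Inequality (\ref{goodineq}) fails only if $Z<\beta/(2h)-3\ell\sigma$. By
Markov's inequality, this has probability at most
$\exp(-3\ell\sigma)\leq2^{-4\ell\sigma}\leq(7n)^{-4\sigma}$.

Only the relative order of the values of $\rho$ matters, so we may take
these values in $[1..n]$. There are then at most $n^{2\sigma}$ pairs
$(Y,\rho)$ with $|Y|=\sigma$, and there are fewer than $2H\leq2n^2$
classes. The total failure probability is at most
$2n^2\sum_{\sigma\geq1}(7^4n^2)^{-\sigma}<0.01$.
\end{proof}

For a real function $\varphi$ defined at both ends of an edge $e=(u,v)$,
let $\rise_\varphi(e)=(\varphi(v)-\varphi(u))^+$. The next theorem plays
the role that the bound on truncated displacements plays in \cite{LC}.

\begin{theorem}\label{key}
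Suppose that the labeling is good. Fix a request $i$ and a vertex $a$, and
let $\varphi$ be either $d_i(a,\cdot)$ or $-d_i(\cdot,a)$. If $\varphi$ is
finite on $Y\subseteq V$, then
\[
 \sum_{e\in E[Y]}\rise_\varphi(e)\leq3w(E[Y])+6\lambda\ell\,|Y| .
\]
\end{theorem}
\begin{proof}
Write $h=h_i$ and $p=p_i$, so that $hp=\lambda$. The function $\varphi$ is
the average of $\varphi_0,\ldots,\varphi_{h-1}$, where $\varphi_c$ is
$d_{i,c}(a,\cdot)$ or $-d_{i,c}(\cdot,a)$, respectively. In either case,
\begin{equation}\label{lipschitz}
 \rise_{\varphi_c}(e)\leq\len_{i,c}(e)\quad\text{for all }e\in E[Y].
\end{equation}

Fix $c$. Choose $\theta$ uniformly from $[0,p)$ and put
$\rho(v)=\lfloor(\varphi_c(v)+\theta)/p\rfloor$. An edge $e\in E[Y]$
belongs to $A(Y,\rho)$ with probability
$\min\{1,\rise_{\varphi_c}(e)/p\}$. For $e\in E_{h,c}$, this probability
is at most $w_e/p$ by (\ref{lipschitz}). Taking expectations over $\theta$
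in (\ref{goodineq}) and multiplying by $p$, we get a bound on the
truncated rises:
\[
 \sum_{e\in E[Y]}\min\{p,\rise_{\varphi_c}(e)\}
 \leq2h\,w(E[Y]\cap E_{h,c})+6\lambda\ell\,|Y| .
\]
By (\ref{lipschitz}), truncation lowers the rise of $e$ by at most $w_e$.
Hence
\[
 \sum_{e\in E[Y]}\rise_{\varphi_c}(e)
 \leq w(E[Y])+2h\,w(E[Y]\cap E_{h,c})+6\lambda\ell\,|Y| .
\]
Average this over $c$. The classes $E_{h,0},\ldots,E_{h,h-1}$ partition
$E$, so the right side becomes $3w(E[Y])+6\lambda\ell|Y|$. By convexity of
$\alpha\mapsto\alpha^+$, the average of the left side is at least
$\sum_{e\in E[Y]}\rise_\varphi(e)$.
\end{proof}

\begin{lemma}\label{cut}
Suppose that the labeling is good. In every call of \textsc{Split}, the
number of edges from $U_2$ to $U_1$ is at most
\[
 \frac{24q}{D}\,\mu(X)\log\frac{\mu(U)}{\mu(X)} .
\]
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{splitting}. In the forward case, let
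$\varphi=\psi$ and call the tail of an edge its \emph{inner} end. In the
backward case, let $\varphi=-\psi$ and call the head the inner end. The
other end is the \emph{outer} end. An edge of $E[U]$ is a boundary edge of
$B(\tau)$ exactly when $\psi$ is at most $\tau$ at its inner end and
greater than $\tau$ at its outer end.

Let $F$ be the set of edges of $E[U]$ whose inner end lies in
$B(r_1+\delta/2)$. The function $\psi$ is finite at both ends of these
edges. For $\tau$ uniform in $[r_1,r_1+\delta/2]$, the expected number of
boundary edges of $B(\tau)$ is at most
$(2/\delta)\sum_{e\in F}\rise_\varphi(e)$. Put $Y=B(r_2)$. The edges of
$F$ are of two kinds.

Case 1: The outer end lies in $Y$. These edges belong to $E[Y]$. By
Theorem~\ref{key}, their rises add up to at most
$3w(E[Y])+6\lambda\ell|Y|$.

Case 2: The outer end lies outside $Y$. Such an edge has
$\rise_\varphi(e)>\delta/2\geq2p_i$. Since also
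$\rise_\varphi(e)\leq w_e+p_i$, we get $w_e>p_i$, and so
$\rise_\varphi(e)\leq2w_e$.

The edges of Case 2 are incident with $Y$ and do not belong to $E[Y]$. By
the definition of $\mu$ and step b,
\[
 \sum_{e\in F}\rise_\varphi(e)\leq\mu(Y)\leq2\mu(B(r_1))\leq2\mu(X).
\]
By step c, the set $X=B(r)$ therefore has at most
$4\mu(X)/\delta=12qN\mu(X)/D$ boundary edges. It remains to note that
$N\leq2g(r'')\leq2g(r)$.
\end{proof}

\begin{lemma}\label{broken}
Suppose that the labeling is good. When \textsc{Order} stops,
\[
 \sum_{Q\ \mathrm{broken}}f(Q)\,d(Q)\leq2L\,\mu(V).
\]
\end{lemma}
\begin{proof}
Consider one split. Each piece that it breaks contains an edge from $U_2$
to $U_1$, and each edge carries at most one unit of flow. Each such piece
has span at most $D$, by the choice of $Q^*$. By Lemma~\ref{cut}, these
pieces contribute at most $24q\,\mu(X)\log(\mu(U)/\mu(X))$ to the sum.

Let $\Phi$ be the sum of $\mu(W)\log\mu(W)$ over all blocks $W$. The split
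lowers $\Phi$ by
\[
 \mu(X)\log\frac{\mu(U)}{\mu(X)}
 +\mu(U\setminus X)\log\frac{\mu(U)}{\mu(U\setminus X)}
 \;\geq\;\mu(X)\log\frac{\mu(U)}{\mu(X)} .
\]
Initially $\Phi=\mu(V)\log\mu(V)$. By (\ref{volume}), we always have
$\Phi\geq\mu(V)\log(\mu(V)/(7n))$. Thus $\Phi$ drops by at most
$\ell\mu(V)$ in all, and the sum is at most
$24q\ell\,\mu(V)=2L\,\mu(V)$.
\end{proof}

\begin{theorem}\label{dichotomy}
If the labeling is good, then the short pieces returned by
\textsc{Order}$(w)$ satisfy $C\leq L^2\lambda n+2LS$.
\end{theorem}
\begin{proof}
The dual of (\ref{lp}) has a free variable $\pi_{i,c}$ for each equation
and a variable $w_e\geq0$ for each edge. It maximizes
\[
 \sum_{i,c}\frac{x_i}{h_i}\,\pi_{i,c}-29L\,w(E)
\]
subject to $\pi_{i,c}\leq w(R)+p_i\nu(o)$ for every offer $o=(i,c,R)$. The
right side of this constraint is $\len_{i,c}(R)$. At the optimum we
therefore have $\pi_{i,c}=d_{i,c}(s_i,t_i)$, and strong duality gives
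\begin{equation}\label{dual}
 C=\sum_ix_i\,d_i(s_i,t_i)-29L\,w(E).
\end{equation}

Let $P$ be a flow path of request $i$. Its consecutive final pieces are
joined by single edges of $P$, and there are fewer joining edges than
pieces. By the triangle inequality,
\[
 d_i(s_i,t_i)\leq w(P)+\sum_{Q\text{ piece of }P}\bigl(d(Q)+p(Q)\bigr).
\]
A short piece has $d(Q)+p(Q)\leq(L+1)p(Q)\leq2Lp(Q)$. A broken piece was
still active after line 3 in the iteration that broke it, so
$d(Q)+p(Q)\leq2d(Q)$. Multiply by $f_P$ and sum over all flow paths. Using
$\sum_Pf_Pw(P)\leq w(E)$, Lemma~\ref{broken}, and (\ref{volume}), we
obtain
\begin{align*}
 \sum_ix_i\,d_i(s_i,t_i)&\leq w(E)+4L\,\mu(V)+2LS\\
 &=(28L+1)\,w(E)+24\ell L\lambda n+2LS .
\end{align*}
Since $28L+1\leq29L$ and $24\ell\leq L$, substitution into (\ref{dual})
proves the theorem.
\end{proof}

\subsection{Ratio Analysis}
In the next two lemmas the labeling is fixed, and expectations are over
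the draws.

\begin{lemma}\label{sampleprofit}
If $C\leq2L^2\lambda n$, then the expected profit of \textsc{Sample} is at
least $\lambda/16$.
\end{lemma}
\begin{proof}
Condition on the event that $o=(i,c,R)$ is drawn; the other draws are
unaffected. Condition (S1) fails with probability at most
$x_i/(8K)\leq1/8$. For each request $i'$, at most one value of $c'$
violates (S2). The offers that violate (S2) thus have total $y$-value at
most $\sum_{i'}x_{i'}/h_{i'}=\Pi/\lambda=K$, so (S2) fails with
probability at most $1/8$. By the edge constraints of (\ref{lp}), (S3)
fails with probability at most $29L\nu(o)/(8K)$.

The expected profit is therefore at least
\[
 \sum_{o=(i,c,R)}\frac{p_iy_o}{8K}
 \Bigl(\frac34-\frac{29L\nu(o)}{8K}\Bigr)
 =\frac1{8K}\Bigl(\frac{3K\lambda}{4}-\frac{29LC}{8K}\Bigr).
\]
By (\ref{assume}) we have $K^2\geq36L^3n$, and so
$29LC/(8K)\leq58L^3n\lambda/(8K)\leq K\lambda/4$. The displayed quantity
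is hence at least $\lambda/16$.
\end{proof}

\begin{lemma}\label{hubprofit}
The expected profit of \textsc{Hub} is at least $3S/(32Ln)$.
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{hubbing}. Since
$1+1/2+\cdots+1/\ell\leq1+q\leq2q$, the chosen type satisfies
$jS_j\geq S/(2q)$. Every piece of type $j$ has at least $2^{j-1}$
vertices. By averaging over the vertices, the sum of $f(Q)p(Q)$ over the
short pieces of type $j$ containing $z$ is at least $2^{j-1}S_j/n$.

Condition on the event that a candidate $P$ is drawn. Condition (H1) fails
with probability at most $2^{-j-3}\leq1/16$, and (H2) fails with
probability at most $2^j\cdot2^{-j-3}=1/8$. On any one edge, the drawing
probabilities of the other candidates add up to at most $2^{-j-3}$. By a
union bound over sets of $\kappa$ candidates, at least $\kappa$ of them
are drawn with probability at most
$2^{-(j+3)\kappa}\leq2^{-\ell}\leq1/(7n)$. Since $P$ has fewer than $n$
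edges, (H3) fails with probability at most $1/7$. Thus $P$ is kept with
conditional probability at least $1/2$, and the expected total profit of
the kept paths is at least
\[
 \frac12\cdot\frac1{2^{j+3}}\cdot\frac{2^{j-1}S_j}{n}=\frac{S_j}{32n}.
\]

Each kept path, together with its return edge, forms a cycle in the
network. By (H1) and (H3), sending $1/\kappa$ around each of these cycles
respects all capacities. The optimal circulation has at least the profit
of this one. As $\kappa\leq2\ell/j$, the expected profit of \textsc{Hub}
is at least
\[
 \frac{S_j}{32n\kappa}\geq\frac{jS_j}{64n\ell}
 \geq\frac{S}{128nq\ell}=\frac{3S}{32Ln}.\qedhere
\]
\end{proof}

\begin{theorem}\label{total}
Under the assumptions of Section~\ref{algorithm}, the expected profit of
\textsc{Route}$(f,\lambda)$ is at least $\lambda/22$.
\end{theorem}
\begin{proof}
Fix a good labeling. If $C\leq2L^2\lambda n$, then
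Lemma~\ref{sampleprofit} gives expected profit at least $\lambda/16$.
Otherwise $S>L\lambda n/2$ by Theorem~\ref{dichotomy}, and
Lemma~\ref{hubprofit} gives at least $3\lambda/64$. By Lemma~\ref{good},
the overall expectation is at least
$0.99\cdot3\lambda/64\geq\lambda/22$.
\end{proof}

\section{Further Discussion}\label{discussion}
It remains to choose $\lambda$ and to remove the assumptions on the input.
We first treat flows of total value at most $2n^2$. In a simple graph
every flow has this property, because $\sum_ix_i\leq m$.

\begin{corollary}\label{smallflow}
Given an EDP instance and a flow of profit $\Pi_0>0$ with
$\sum_ix_i\leq2n^2$, we can find in polynomial time a random routing of
expected profit $\Omega(\Pi_0/(L^{3/2}\sqrt n))$.
\end{corollary}
\begin{proof}
Round every profit down to a power of two. The flow now has profit
$\Pi_1\geq\Pi_0/2$. Delete the requests with $p_i<\Pi_1/(4n^2)$. They
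contribute at most $\Pi_1/2$, so the remaining profit $\Pi$ lies in
$[\Pi_1/2,\Pi_1]$. Let $\lambda$ be the largest power of two not exceeding
$\Pi/(6L^{3/2}\sqrt n)$. Then $\lambda\geq\Pi_0/(48L^{3/2}\sqrt n)$.

If some remaining request with $x_i>0$ has $p_i>\lambda$, we route it
alone. Otherwise all such requests satisfy
$\lambda/n^2\leq\Pi/(4n^2)\leq p_i\leq\lambda$. Hence (\ref{assume})
holds, and Theorems~\ref{correctness} and \ref{total} apply.
\end{proof}

We handle larger flows together with the more general \emph{unsplittable
flow} problem. Here each edge $e$ has a capacity $\capa(e)$ and each
request has a positive demand. A routing assigns one path to each selected
request, and the demands routed through $e$ must add up to at most
$\capa(e)$. In the flow relaxation, the edge constraints are weighted by
the demands and have right side $\capa(e)$. The \emph{no-bottleneck
assumption} is that the largest demand is at most the smallest capacity.
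EDP is the case in which all demands and capacities are 1. The next lemma
is standard, and so is the separation into small and large demands that
follows it (see \cite{BS,KS}).

\begin{lemma}\label{wide}
Suppose that a flow has profit $\Pi$, and that for some $\gamma>0$ it
serves only demands of at most $\gamma$ and uses only edges of capacity at
least $3\gamma$. Then we can find in polynomial time a random routing of
expected profit at least $\Pi/(20\sqrt n)$.
\end{lemma}
\begin{proof}
Scale so that $\gamma=1$, and let $\eta=1/(10\sqrt n)$. Draw each flow
path $P$ independently with probability $\eta f_P$. Keep a drawn path if
no other path of its request is drawn and, on each of its edges $e$, the
other drawn paths have total demand at most $\capa(e)-1$. The kept paths
form a routing.

By the Chernoff bound, a sum of independent $[0,1]$-valued variables with
mean at most $M$ reaches a value $\alpha\geq M$ with probability at most
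$(3M/\alpha)^\alpha$. Take $M=\eta\,\capa(e)$ and $\alpha=\capa(e)-1$.
Since $\alpha\geq2\capa(e)/3\geq2$, the condition on $e$ fails with
probability at most $(4.5\eta)^2<0.21/n$. A drawn path is thus kept with
probability at least $1-\eta-0.21\geq1/2$.
\end{proof}

\begin{theorem}\label{result}
There is a randomized polynomial-time algorithm that, given an instance of
EDP, or of unsplittable flow under the no-bottleneck assumption, on a
directed graph with $n$ vertices, returns a routing of expected profit
\[
 \Omega\left(\frac{\Pi^*}{\sqrt n\,(\log n\log\log n)^{3/2}}\right),
\]
where $\Pi^*$ is the optimum of the flow relaxation. In particular, the
integrality gap of the relaxation is
$O(\sqrt n\,(\log n\log\log n)^{3/2})$.
\end{theorem}
\begin{proof}
Scale demands and capacities so that the smallest capacity is 1, and
compute an optimal flow. Let $f^{(1)}$ be its part that serves demands of
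at most $1/3$. Lemma~\ref{wide} applies to $f^{(1)}$ with $\gamma=1/3$.

For the other requests we form a new instance. Raise their demands to 1,
round all capacities down to integers, and then merge parallel edges,
adding their capacities. A routing of the new instance gives a routing of
the original one, since its paths can be distributed among the merged
edges. On each original edge $e$, the flow paths of these requests have
total value at most $3\capa(e)\leq6\lfloor\capa(e)\rfloor$. Dividing their
values by 6 therefore gives a flow of the new instance. Let $f^{(2)}$
consist of its paths that use only edges of capacity at least 3, and let
$f^{(3)}$ be the rest. Lemma~\ref{wide} applies to $f^{(2)}$ with
$\gamma=1$.

Every path of $f^{(3)}$ contains an edge of capacity at most 2, and the
new graph has at most $n^2$ edges. Hence $f^{(3)}$ has total value at most
$2n^2$. Replace each edge $e$ of the new graph by
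$\min\{\capa(e),2n^2\}$ parallel edges of capacity 1. Spread the flow of
each request evenly over the copies, and decompose it into paths again.
Corollary~\ref{smallflow} applies to the resulting flow.

The profits of the three flows satisfy
$\Pi^{(1)}+6\Pi^{(2)}+6\Pi^{(3)}=\Pi^*$, so one of them is at least
$\Pi^*/13$. We round that flow. Since $L=O(\log n\log\log n)$, the stated
bound follows.
\end{proof}

\section{Concluding Remarks}
Together with the $O(\sqrt m)$ bound of \cite{BS}, Theorem~\ref{result}
gives the ratio $\tilde{O}(\min\{\sqrt m,\sqrt n\})$ for directed EDP. The
integrality gap of the flow relaxation is now known to be $\sqrt n$ up to
a polylogarithmic factor. By \cite{GKRSY}, no randomized polynomial-time
algorithm achieves a smaller exponent unless
$\mathrm{NP}\subseteq\mathrm{BPP}$. We have not removed the factor
$(\log n\log\log n)^{3/2}$, which comes from region growing, from the
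union bound in Lemma~\ref{good}, and from the rounding in \textsc{Hub}.
Whether the gap is $O(\sqrt n)$, as it is for DAGs, remains open.

\end{document}
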